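# Classification of solutions of the mean field equation on the sphere up to mass 24π, and rigidity of the Hawking mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all solutions of $\Delta u+\lambda(e^u-1)=0$ on the round two-sphere for $2<\lambda\le 6$. Every solution is axially symmetric and even. For $4<\lambda<6$ there is exactly one nonzero solution up to rotation, and for $\lambda=6$ there is none. This proves a conjecture of Shi, Sun, Tian and Wei, and it settles Bartnik's rigidity problem for the Hawking mass of stable constant mean curvature spheres.

## 1. Introduction

We study smooth solutions of
$$\Delta u+\lambda(e^u-1)=0\qquad\text{on the unit sphere }S^2\subset\mathbb R^3. \tag{1}$$
Their total mass is $\lambda\int e^u=4\pi\lambda$. With $\lambda=N+2$, stereographic projection turns (1) into the assigned Gauss curvature problem of Dolbeault, Esteban and Tarantello [DET].

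**Previous results.** Gui and Moradifam [GM1] proved that $u\equiv0$ when $2<\lambda\le4$, settling a conjecture of Chang and Yang. Nonzero solutions exist for $4<\lambda<6$ by work of Lin [L], and [DET] constructs global branches of axially symmetric solutions. Sun [S] reduced Bartnik's rigidity problem [B] to the assertion that $u\equiv 0$ when $\lambda=6$, and proved this for small $u$.

Shi, Sun, Tian and Wei [SSTW] conjectured that all solutions with $4<\lambda\le6$ are even and axially symmetric, and asked for their exact number. Axial symmetry in this range, and triviality at $\lambda=6$, were known under any one of the following extra hypotheses:

- $u(x)=u(-x)$, or $\lambda e^u\le12$ [SSTW];
- all hemispheres have the same mass (Gui, Hang, Moradifam and Wang [GHMW]);
- the normal derivative of $u$ has a zero on every great circle (Gui and Moradifam [GM2], 2026).

We remove these hypotheses and count the solutions.

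**Theorem A.** *Let $2<\lambda\le6$. Every solution of (1) is axially symmetric and satisfies $u(x)=u(-x)$. If $\lambda\le4$ or $\lambda=6$, then $u\equiv0$. If $4<\lambda<6$, there is exactly one nonzero solution up to rotation.*

In particular, the problem of [DET] has exactly two radial solutions at the level $2\pi(N+2)$ when $2<N<4$, as conjectured there. The endpoint $6$ is the natural one. Gui and Hu [GH] construct solutions without axial symmetry, and they indicate a family that blows up at the vertices of an equilateral triangle, along which $\lambda\to6$.

**Theorem B.** *Let $\varepsilon\in\{0,1\}$. Let $\Omega$ be a compact connected oriented Riemannian three-manifold with scalar curvature $R\ge-6\varepsilon$. Suppose that $\Sigma=\partial\Omega$ is a stable sphere of constant outward mean curvature $H>0$ with zero Hawking mass, that is, $\int_\Sigma(H^2-4\varepsilon)=16\pi$. Then $\Omega$ is isometric to a geodesic ball in $\mathbb R^3$ if $\varepsilon=0$, and in $\mathbb H^3$ if $\varepsilon=1$.*

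**Method.** Gui and Moradifam [GM2] compare $u$ with its reflections and use the hairy ball theorem. We compare $u$ with its images under half-turns, and find an Euler class obstruction that needs no extra hypothesis (§3). This produces two mirror symmetries (§4). To pass to axial symmetry, we show that all angular Fourier coefficients of $e^u$ are nonnegative and use these signs in an identity for the Schwarzian of $u$ (§§5–6). The axially symmetric solutions are counted in §7.

Throughout, $2<\lambda\le 6$ and $\mu=\lambda-2$. We write $\vartheta$ for colatitude, $\theta$ for longitude, and $\mathsf N,\mathsf S$ for the poles. Solutions are real analytic and satisfy the Kazdan–Warner identities (see [SSTW])
$$\int_{S^2}e^ux_i=\int_{S^2}u\,x_i=0. \tag{2}$$
Since $\nabla x_3$ is a conformal field with divergence $-2x_3$, differentiating (1) gives
$$(\Delta+\lambda e^u)\zeta=2\mu x_3,\qquad \zeta:=2x_3-\nabla x_3\cdot\nabla u. \tag{3}$$

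## 2. Counting nodal domains

We use two classical facts; see [BZ, §2] and [Ha].

- *Bol's inequality.* A simply connected domain with curvature $K\le k$, area $A$ and boundary length $\ell$ satisfies $\ell^2\ge4\pi A-kA^2$.
- *The Fiala–Hartman inequality.* In a Riemannian disc $D$, let $D_s$ be the set of points at distance greater than $s$ from $\partial D$, and let $\ell(s)$ be the length of $\partial D_s$. Then $\ell'(s)\le-2\pi+\int_{D_s}K$ in the sense of distributions, as long as $D_s\neq\emptyset$.

Let $m_u(E)$ and $\ell_u(E)$ be the area and boundary length of $E$ in the metric $\lambda e^ug_{S^2}$. By (1), this metric has curvature less than $1/2$. Hence every smooth disc $E$ satisfies, with strict inequality,
$$\ell_u(E)^2\ge I(m_u(E)),\qquad I(m):=\tfrac12m(8\pi-m). \tag{4}$$
The function $\sqrt{I_+}$ is subadditive, so (4) passes to disjoint unions.

A curvature bound alone does not give (4) for annuli, because of thin necks. The next lemma uses the equation to rule these out.

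**Lemma 1.** *Let $E$ be an annulus with analytic boundary. Suppose its two complementary discs $C_0,C_\infty$ contain a pair of antipodal points, one in each, and that $m_u(C_0),m_u(C_\infty)\ge8\pi$. Then (4) holds.*

*Proof.* Take a stereographic coordinate $z$ with $0\in C_0$ and $\infty\in C_\infty$, and write the metric as $e^U|dz|^2$. Then $\Delta U+e^U=\mu\,\Delta\log(1+|z|^2)$. Solve $-\Delta q=e^U$ in $E$ with $q=0$ on $\partial E$, and put $h=U-q$. Define $a,b$ by
$$8\pi a=m_u(C_0)+\int_{\partial C_0}|\nabla q|,\qquad 8\pi b=m_u(C_\infty)+\int_{\partial C_\infty}|\nabla q|.$$
Then $a,b\ge1$, $a+b=\lambda/2$, and
$$e^{h/2}=e^{h_0}\,|z|^{-2a}(1+|z|^2)^{a+b-1},$$
where $h_0$ is harmonic in $E$ with zero flux around the hole.

Splitting the beta integral $B(a,b)$ at the point $|z|^2/(1+|z|^2)$ gives
$$|z|^{-2a}(1+|z|^2)^{a+b-1}=\varphi_{a,b}(z)+|z|^{-2}\varphi_{b,a}(1/z),$$
$$\varphi_{a,b}(z):=\frac1{B(a,b)}\int_0^1s^{a-1}\big(1+(1-s)|z|^2\big)^{b-1}ds .$$
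As an average of log-subharmonic functions, $\varphi_{a,b}$ is log-subharmonic on $\mathbb C$. Extend $h_0$ smoothly over $C_0$. The metric with length element $e^{h_0}\varphi_{a,b}|dz|$ then has $K\le0$ on $E$, and $\int_{C_0}K\le0$.

We claim that in this metric $4\pi\,\mathrm{area}\le\mathrm{length}^2$ for every smooth disc or essential annulus $E'\subset E$. For discs this is Bol's inequality. For an annulus, let $\ell_0,\ell_1$ be the lengths of its outer and inner boundary curves, and let $s_0$ be the distance between them. Let $D\supset C_0$ be the disc bounded by the outer curve. For $s<s_0$ we have $\int_{D_s}K\le0$, so $\ell'\le-2\pi$ and
$$4\pi\,\mathrm{area}(D\setminus D_s)\le\ell_0^2-\ell(s)^2.$$
One cut of length $s_0-s$ makes all components of $E'\cap D_s$ simply connected. Therefore
$$4\pi\,\mathrm{area}(E')\le\ell_0^2-\ell(s)^2+\big(\ell(s)+\ell_1+2(s_0-s)\big)^2.$$
Letting $s\to s_0$ and using $\ell(s)\le\ell_0$ proves the claim.

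The same claim holds for the second summand, by inversion. By Minkowski's inequality it holds for their sum, the length element $e^{h/2}|dz|$.

We finish as in [Su]. Let $M(s)$ and $J(s)$ be the integrals of $e^U$ and $e^h$ over $\{q>s\}$. The components of this set are discs or essential annuli, since $q$ is superharmonic. We have $M=\int_{q=s}|\nabla q|$ and $M'=e^sJ'$. Cauchy–Schwarz and the claim give $-J'M\ge4\pi J$. Multiplying by $e^s$ and integrating yields $\frac12M(0)^2\ge4\pi(M(0)-J(0))$. Hence $\ell_u(E)^2\ge4\pi J(0)\ge I(M(0))$. ∎

Let $u\not\equiv v$ be two solutions, and put $m=m_u+m_v$. Their difference solves a linear equation $\Delta w+Vw=0$. Its nodal set is therefore a finite graph. At a zero of order $j$ the leading Taylor term is harmonic, and $2j$ arcs meet at equal angles [C]. We call a zero *singular* if $j\ge2$.

The next lemma is the sphere covering inequality of [GM1], with the proof of [GHM].

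**Lemma 2.** *Let $\omega$ be a nodal domain on which $v>u$. Suppose (4) holds for each component of $\omega\cap\{v-u>s\}$, for every regular value $s>0$. Then $m(\omega)\ge8\pi$. The inequality is strict if these components are discs.*

*Proof.* Let $A(s)$ and $B(s)$ be the values of $m_u$ and $m_v$ on that set. Then $B'=e^sA'$, and $B-A$ is the integral of $|\nabla(v-u)|$ over its boundary. Cauchy–Schwarz and (4) give $-A'(B-A)\ge I(A)$, that is,
$$\tfrac12(e^sA^2-B^2)'\ge4\pi e^sA.$$
Integration gives $\frac12(B^2-A^2)(0)\ge4\pi(B-A)(0)$. ∎

A *nodal disc* is a face, that is, a complementary component, of one connected component of the nodal set.

**Lemma 3.** (a) *Every nodal disc $D$ has $m(D)>8\pi$. If $D$ contains at least two nodal domains, then $m(D)>16\pi$.*

(b) *If $R$ is a reflection and $u\not\equiv u\circ R$, then $u-u\circ R$ has exactly two nodal domains in each hemisphere bounded by the mirror.*

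*Proof.* A nodal disc $D$ contains exactly one nodal domain $\omega$ adjacent to $\partial D$. Label the two solutions so that $v>u$ on $\omega$. Each component $K_i$ of $D\setminus\omega$ is the closure of a union of smaller nodal discs. The divergence theorem gives
$$m_u(D)<m_v(D),\qquad m_u(K_i)>m_v(K_i). \tag{5}$$
Let $E$ denote a component of a superlevel set as in Lemma 2. Since $v-u$ is superharmonic in $\omega$, each hole of $E$ in $D$ contains some $K_i$.

(a) We use induction on the number of nodal domains. If $D=\omega$, apply Lemma 2. Otherwise $m(K_1)>8\pi$. Suppose $m(D)\le16\pi$, so that $m_u(D)<8\pi$. Let $E_j$ be the holes of $E$, and let $\hat E$ be $E$ with its holes filled. Apply (4) to these discs. Since $I(m)=I(8\pi-m)$, subadditivity gives
$$\ell_u(E)\ge\sqrt{I(8\pi-m_u(\hat E))}+\sum_j\sqrt{I(m_u(E_j))}\ge\sqrt{I(m_u(E))}.$$
Thus $m(\omega)\ge8\pi$, a contradiction.

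(b) Let $D$ be the hemisphere, so $m(D)=4\pi\lambda\le24\pi$. By (2), it contains at least two nodal domains. Suppose it contains three or more.

By (a), the nodal component containing $\partial D$ cannot subdivide $D$. So $D$ is a nodal disc, there are at most two sets $K_i$, and their total mass $m$ exceeds $16\pi$. By (5),
$$m_u(K_i)>4\pi,\qquad 8\pi<\sum_i m_u(K_i)<m_u(D)<2\pi\lambda<m_u(S^2\setminus D).$$
We check (4) for $E$. It holds if $E$ has no hole. If one hole contains all the $K_i$, Lemma 1 applies. Otherwise some hole $E_1$ contains one of the $K_i$ and misses the other. Then $4\pi<m_u(E_1)<8\pi-m_u(E)$, so
$$\ell_u(E)^2\ge I(m_u(E_1))\ge I(m_u(E)).$$
Hence $m(\omega)\ge8\pi$ and $m(D)>24\pi$, a contradiction. ∎

Part (a) uses the two solutions only near $\overline D$.

## 3. Every solution has a half-turn symmetry

For $n\in S^2$, let $H_n$ be the rotation by $\pi$ about $n$, and put $w_n=u-u\circ H_n$. This function is odd under $H_n$. It vanishes at $\pm n$, and $\nabla w_n(\pm n)=2\nabla u(\pm n)$.

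Suppose $w_n\not\equiv0$, and project its nodal graph to the sphere $S^2/H_n$. The images of $\pm n$ are the only vertices of odd valence, so they lie in one component $\mathcal G$. Each face of $\mathcal G$ lifts to two nodal discs. Choosing one lift of each face gives total mass $4\pi\lambda\le24\pi$.

By Lemma 3(a), either $\mathcal G$ has one face, or it has two faces and is the whole projected nodal set. Removing from $\mathcal G$ the edges of a simple arc between the odd vertices leaves either no edges or a single cycle. Thus $n$ has one of the following types.

- **Type 0.** The projected nodal set is an arc.
- **Type 1.** $\mathcal G$ is an arc, and there are other components.
- **Type 2.** The projected nodal set is an arc and a circle touching it from one side at an interior point.
- **Type 3.** It is an arc and a circle crossing it at an interior point.
- **Type 4.** It is an arc and a circle attached at one endpoint.

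In type 1, two singular zeros in one lifted face would produce either three disjoint nodal discs, or two disjoint ones of which one contains a sign change. Lemma 3(a) excludes both. Hence, in all types,
$$w_n\text{ has at most one }H_n\text{-orbit of singular zeros.} \tag{6}$$

**Proposition 4.** *There is an $n$ with $u\circ H_n=u$.*

*Proof.* Suppose not. We construct a nowhere vanishing continuous section of $TS^2\otimes_{\mathbb C}TS^2$. This is impossible, since that bundle has Euler number $4$.

*Step 1: the parameter sets.* In types 2 and 4, the circle bounds an open disc that misses the arc. This disc lifts to one positive and one negative nodal domain. Call the negative one the *island*. The arc lifts to a Jordan curve $\Gamma_n$ through $\pm n$. Orient $\Gamma_n$ so that the island lies on its left.

Let $\mathcal L$ be the set of $n$ of type 2 for which the island touches the part of $\Gamma_n$ running from $n$ to $-n$. Let $\mathcal R$ be the set of the other parameters of type 2. Let $\mathcal U$ and $\mathcal V$ be the sets of type 1 and type 4. Then $\mathcal V$ is the disjoint union of the compact sets $\{n:\nabla u(n)=0\}$ and $\{n:\nabla u(-n)=0\}$. Put $M=S^2\setminus\mathcal V$.

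Types 0 and 1 are open conditions, because regular nodal curves and sign changes persist. In types 2 and 3 the singular zeros are nondegenerate saddles, which either persist or resolve in one of two ways. Both resolutions of type 3 have type 0. Those of type 2 have types 0 and 1. If the saddles persist, so do the type and the label $\mathcal L$ or $\mathcal R$. Consequently $\mathcal U$ is open, while $\mathcal L$, $\mathcal R$ and $\mathcal A:=\mathcal U\cup\mathcal L\cup\mathcal R$ are closed in $M$.

*Step 2: the picture near $\mathcal V$.* For $n\in\mathcal V$, let $p\in\{n,-n\}$ be the critical point. There $w_n$ vanishes to order three, and the island occupies one of the three negative sectors. Let $e(n)\in n^\perp$ be the unit bisector of that sector. It depends continuously on $n\in\mathcal V$. Extend $p$ and $e$ continuously to a neighborhood of $\mathcal V$, keeping $p\in\{n,-n\}$ and keeping $e(n)$ the bisector of a negative sector of the harmonic cubic Taylor term at $p$.

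Use a positively oriented stereographic coordinate $z$ centered at $p$, with $e(n)$ along the positive real axis. Oddness and the linear equation for $w_n$ give
$$w_n=c\,\mathrm{Re}\big(3\delta^2e^{-i\varphi}z-z^3\big)+O(\delta^2|z|^3+|z|^5),$$
with the corresponding estimates for derivatives. Here $c>0$ is bounded away from zero, $\varphi$ is the argument of $\nabla u(p)$, and $\delta\to0$ as $n$ tends to a point $n_0\in\mathcal V$.

Fix $r$ small and $C$ large, and let $n\in M$ be close to $n_0$. The nodal set has three parts.

- For $|z|\ge r$, it is a small deformation of the nodal set of $w_{n_0}$. One arc joins the directions $\pm30^\circ$, and one joins $\pm150^\circ$. A third passes through $-p$ and joins $\pm90^\circ$.
- For $C\delta\le|z|\le r$, it consists of six arcs close to those six rays.
- For $|z|\le C\delta$, the function $w_n(\delta y)/(c\delta^3)$ is $C^2$-close to $h_\varphi(y)=\mathrm{Re}(3e^{-i\varphi}y-y^3)$.

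The critical values of $h_\varphi$ are $\pm2\cos(3\varphi/2)$. So its zero set is regular unless $\varphi=\pm\pi/3$ or $\varphi=\pi$.

Now $h_0=y_1(3-y_1^2+3y_2^2)$, and $h_{\pm2\pi/3}$ are its rotations through $\pm120^\circ$. Hence $|\varphi|<\pi/3$ gives type 1, and $\pi/3<|\varphi|<\pi$ gives type 0. The model $h_\pi=y_1(-3-y_1^2+3y_2^2)$ gives type 3. Finally,
$$h_{\pi/3}\big(e^{-i\pi/6}(y_1+iy_2)\big)=y_2(3-3y_1^2+y_2^2).$$
This gives type 2, with the island touching the part of $\Gamma_n$ that joins $p$ to the ray at $-90^\circ$. With our orientation, that part leaves $p$. For $\varphi=-\pi/3$, the island touches the part that arrives at $p$.

Let $\psi\in(-\pi,\pi]$ be the angle from $e(n)$ to $\nabla u(p)$, measured in the orientation of $T_nS^2=n^\perp$. Then $\psi=\varphi$ if $p=n$, and $\psi=-\varphi$ if $p=-n$. In both cases $\psi=\pi/3$ corresponds to $\mathcal L$. By compactness and the stability used in Step 1, there is a closed neighborhood $O$ of $\mathcal V$ such that, in $O\setminus\mathcal V$,
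$$\{|\psi|\le\tfrac\pi6\}\subset\mathcal U,\qquad \mathcal A\subset\{|\psi|<\tfrac\pi2\},\qquad \mathcal L\subset\{\psi>\tfrac\pi6\},\qquad\mathcal R\subset\{\psi<-\tfrac\pi6\}. \tag{7}$$

*Step 3: the section.* Choose a continuous function $\tau_0$ equal to $0$ on $[-\pi,-\pi/6]$ and to $1$ on $[\pi/6,\pi]$. By (7) and Tietze's theorem, there is a continuous $\tau:\mathcal A\to\mathbb R$ with $\tau=1$ on $\mathcal L$, $\tau=0$ on $\mathcal R$, and $\tau=\tau_0(\psi)$ on $\mathcal A\cap O$.

Put $\gamma=e^{-2\pi i\tau}$ on $\mathcal A$ and $\gamma=1$ on $M\setminus\mathcal U$. These two closed sets cover $M$, and the definitions agree on their intersection. So
$$\sigma(n)=\gamma(n)\,\frac{\nabla u(n)}{|\nabla u(n)|}\otimes\frac{\nabla u(-n)}{|\nabla u(-n)|}$$
is a continuous unit section over $M$. By (7), on $O\setminus\mathcal V$ it equals
$$e^{i\beta}\,e(n)\otimes\frac{\nabla u(-p)}{|\nabla u(-p)|},\qquad\beta=\psi-2\pi\tau_0(\psi).$$
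The real function $\beta$ is continuous, since it takes the same value at $\psi=\pm\pi$. Multiply $\beta$ by a cutoff that vanishes near $\mathcal V$ and equals $1$ near $\partial O$. The resulting unit section extends over $\mathcal V$, which is the desired contradiction. ∎

## 4. Mirror symmetries

Let $R_i$ be the reflection $x_i\mapsto-x_i$. Choose coordinates so that $u$ is invariant under $H_{e_3}$ and its Hessian at $\mathsf N$ is diagonal.

The function $u-u\circ R_2$ is odd in $x_1$ and in $x_2$, and vanishes to order at least four at $\mathsf N$. If it were nonzero, it would change sign in each of the four lunes cut out by $x_1x_2=0$, contrary to Lemma 3(b). Thus **$u$ is even in $x_1$ and $x_2$** (compare [GM2, §3]).

**Lemma 5.** *If $u$ is even in $x_i$ and $x_j$, then $(x_i\partial_j-x_j\partial_i)u$ does not change sign in $\{x_i>0,\ x_j>0\}$.*

*Proof.* Let $T_\epsilon$ be the rotations generated by this field. The solutions $u\circ T_\epsilon$ and $u\circ T_{-\epsilon}$ are mirror images under both $R_i$ and $R_j$. By Lemma 3(b), their difference does not change sign in the lune. Divide by $2\epsilon$ and let $\epsilon\to0$. ∎

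Through the end of §6 we suppose that $u$ is not axially symmetric about any axis. By Lemma 5 and the strong maximum principle, after exchanging $x_1$ and $x_2$ if necessary,
$$u_\theta<0\qquad\text{for }0<\theta<\pi/2,\quad 0<\vartheta<\pi. \tag{8}$$

Moreover, **$u$ is not even in $x_3$**, by the following argument from [SSTW]. Let $X_i$ be the rotation field about $e_i$, and let $L=\Delta+\lambda e^u$. Then $LX_3u=0$ and $LX_1X_2u=-\lambda e^uX_1u\,X_2u$. Therefore
$$\int e^uX_1u\,X_2u\,X_3u=0.$$
If $u$ were even in all three variables, the integrand would have one sign by Lemma 5. Analyticity would then force $X_iu\equiv0$ for some $i$.

**Lemma 6.** *Let $u$ be any solution that is even in $x_1$ and $x_2$ but not in $x_3$. Put $n_s=(\cos s,\sin s,0)$. Then $u(\mathsf N)\ne u(\mathsf S)$, and no $w_{n_s}$ has a singular zero. The nodal set of $w_{n_0}=u-u\circ R_3$ consists of three disjoint Jordan curves: the equator and one curve around each pole.*

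*Proof.* Suppose $w_{n_s}\not\equiv0$. This function equals $w_{n_{s+\pi/2}}$, so its singular set is invariant under the half-turns about $n_s$, $n_{s+\pi/2}$ and $e_3$. Applying (6) to both $n_s$ and $n_{s+\pi/2}$ shows that the singular set lies in $\{\mathsf N,\mathsf S\}$.

For $s=0$, the equator is therefore a regular component of the nodal set. If $\mathsf N$ were a zero, it would be singular, and there would be at least three nodal domains in the northern hemisphere. Lemma 3(b) excludes this.

Thus $w_{n_s}(\mathsf N)=u(\mathsf N)-u(\mathsf S)\neq0$ for all $s$, and there are no singular zeros. By Lemma 3(b), $w_{n_0}$ has exactly one nodal curve in the open northern hemisphere. The disc that it bounds is invariant under $H_{e_3}$, so it contains the fixed point $\mathsf N$. ∎

Replacing $u$ by $u\circ R_3$ if necessary, we may therefore assume
$$u(\mathsf N)>u(\mathsf S),\qquad \nu:=u_\vartheta|_{\vartheta=\pi/2}>0. \tag{9}$$

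## 5. Fourier coefficients and the values at the poles

Put $x=x_3=\tanh t$, $\rho=1-x^2$ and $W=\lambda\rho e^u$. In this section primes denote $t$-derivatives, so $x'=\rho$ and $\rho'=-2x\rho$. Equation (1) becomes
$$u_{tt}+u_{\theta\theta}+W=\lambda\rho .$$
Write $f_m(t)$ for the coefficient of $e^{im\theta}$ in a function $f$. By the mirror symmetries, $u_m$ and $W_m$ are real, even in $m$, and zero for odd $m$. Smoothness at the poles gives $W_m=O(e^{-(|m|+2)|t|})$, and all derivatives of $u$ are $O(e^{-2|t|})$.

**Lemma 7.** *Under (8), $W_m\ge0$ for all $m$, and $W_2>0$.*

*Proof.* Regard $u$ as a smooth function of $t$ and $y=\cos2\theta\in[-1,1]$. Put $v_j=\partial_y^ju$ and $\psi_j=v_j\sin^j2\theta$. Then $\partial_y^jW=W(v_j+P_j)$, where $P_j$ is a polynomial with nonnegative coefficients in $v_1,\dots,v_{j-1}$, and $P_1=0$.

Use $\partial_\theta^2=4[(1-y^2)\partial_y^2-y\partial_y]$ and differentiate the equation $j\geq 1$ times in $y$. On the strip $0<\theta<\pi/2$ we obtain
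$$-(\partial_t^2+\partial_\theta^2+W)\psi_j+\frac{4j(j-1)}{\sin^22\theta}\,\psi_j=WP_j\sin^j2\theta. \tag{10}$$
Each $\psi_j$ vanishes on the sides of the strip and decays exponentially with its derivatives.

The function $\psi_1=-u_\theta/2$ is a positive solution of the homogeneous equation. Hence $\int(|\nabla f|^2-Wf^2)\ge0$ for every $f\in H^1_0$ of the strip. Testing (10) with the negative part of $\psi_j$ now shows, by induction, that $\psi_j\ge0$ for all $j\ge2$.

Thus $\partial_y^jW\ge0$ for all $j$, and $\partial_yW>0$ in the strip. The lemma follows from Jacobi's formula
$$\int_0^\pi f(\cos\alpha)\cos j\alpha\,d\alpha=\frac1{(2j-1)!!}\int_0^\pi f^{(j)}(\cos\alpha)\sin^{2j}\alpha\,d\alpha. \qquad∎$$

Define
$$p=u_t-iu_\theta,\qquad Q=(\partial_t-i\partial_\theta)p+2xp-\tfrac12p^2.$$
Up to a constant factor, $Q$ is the Schwarzian of $e^ug_{S^2}$ relative to $g_{S^2}$. We have $(\partial_t+i\partial_\theta)p=\lambda\rho-W$ and $(\partial_t-i\partial_\theta)W=(p-2x)W$. Consequently $(\partial_t+i\partial_\theta)Q=-\mu\rho p$, that is,
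$$Q_m'-mQ_m=-\mu\rho\,p_m. \tag{11}$$
Also $p_0'=\lambda\rho-W_0$. For $m>0$, Lemma 7 gives
$$p_m=\int_t^\infty e^{m(t-s)}W_m\,ds\ge0,\qquad p_{-m}=-\int_{-\infty}^te^{m(s-t)}W_m\,ds\le0. \tag{12}$$
In particular,
$$Q_0=p_0'+2xp_0-\tfrac12p_0^2+E,\qquad E:=-\sum_{m>0}p_mp_{-m}\ge0. \tag{13}$$
These formulas also hold for solutions depending only on $x_3$, with $E=0$.

**Lemma 8.** *The function $Q_0$ has no zero in either of the following cases:*

(i) *(8) holds and $u(\mathsf N),u(\mathsf S)>0$; in this case $Q_0>0$.*

(ii) *$u$ is a nonzero solution depending only on $x_3$.*

*Proof.* Since $Q_0\to0$ at both ends, (11) gives
$$Q_0=\mu\int_t^\infty\rho p_0=-\mu\int_{-\infty}^t\rho p_0=O(\rho^2).$$
In case (i), $p_0'=\lambda\rho-W_0<0$ for large $|t|$. So $tp_0>0$ and $Q_0>0$ for large $|t|$.

Put $Y=\rho^2e^{u_0/2}$ and $g=Q_0/Y$. Then $g$ is bounded, and
$$Yg'=-\mu\rho p_0+(4x-\tfrac12p_0)Q_0$$
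tends to zero at both ends. Differentiating and using (11) and (13) gives
$$(Yg')'=\mu\rho E+\big[(6-\tfrac32\lambda)\rho+\tfrac12W_0\big]Yg. \tag{14}$$
The bracket exceeds $-3\rho$, because $\lambda\le6$.

Suppose $g$ has a zero. In case (i), let $g_1,g_2$ be the restrictions of $g$ to the two unbounded components of $\{g>0\}$. In case (ii), let them be the restrictions to the two sides of a zero. Extend them by zero. They are nonzero and disjointly supported, and (14) gives
$$\int Yg_i'^2<3\int\rho Yg_i^2.$$
Some nonzero linear combination $f$ of $g_1,g_2$ has $\int\rho Yf=0$, and it satisfies the same strict inequality.

On the other hand, $\Phi=-\log(\rho Y)$ satisfies $\Phi''=(6-\frac\lambda2)\rho+\frac12W_0\ge3\rho$. The Brascamp–Lieb inequality [BL, Theorem 4.1] states that
$$\int f^2e^{-\Phi}\le\int\frac{f'^2}{\Phi''}\,e^{-\Phi}\qquad\text{whenever}\quad\int fe^{-\Phi}=0.$$
It gives $3\int\rho Yf^2\le\int Yf'^2$, a contradiction. ∎

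**Proposition 9.** *Under (8), the values $u(\mathsf N)$ and $u(\mathsf S)$ are not both positive.*

*Proof.* Suppose they are, so that $Q_0>0$. Put $a=e^{-2t}p_2$ and $q=e^{-2t}Q_2$. By (11) and (12), both are bounded, and
$$a>0,\qquad a'=-e^{-2t}W_2<0,\qquad q'=-\mu\rho a,\qquad q(+\infty)=0.$$
By (12), $\frac12(p^2)_2=p_0p_2+\sum_{m>0}p_{m+2}p_{-m}\le p_0p_2$. Hence
$$q\ge a'+(4+2x)a-p_0a.$$
Multiply by $\rho$ and integrate. Since $\int\rho q=\mu\int(1+x)\rho a$ and $\int\rho a'=2\int x\rho a$, we find
$$(\mu-4)\int(1+x)\rho a\ \ge\ -\int\rho p_0a=\frac1\mu\int Q_0'a=-\frac1\mu\int Q_0a'>0.$$
This contradicts $\mu\le4$. ∎

## 6. Proof of axial symmetry

We derive a contradiction from (8) and (9). Consider the rotational derivatives
$$\xi=(x_3\partial_1-x_1\partial_3)u=\cos\theta\,u_\vartheta-\sin\theta\cot\vartheta\,u_\theta,$$
$$\eta=(x_3\partial_2-x_2\partial_3)u=\sin\theta\,u_\vartheta+\cos\theta\cot\vartheta\,u_\theta,$$
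and the octants $O_\pm=\{x_1>0,\ x_2>0,\ \pm x_3>0\}$.

The function $\xi$ is a $C^1$ limit of difference quotients $(u\circ T_\epsilon-u\circ T_{-\epsilon})/2\epsilon$. The two solutions here are mirror images under $R_1$. On the equator $\xi=\nu\cos\theta$, so for small $\epsilon$ the quotient is positive on the half-equator $\{x_3=0,\ x_1>0\}$.

If $\xi$ took negative values in both $O_+$ and $O_-$, the quotient would have at least three nodal domains in $\{x_1>0\}$, contrary to Lemma 3(b). So $\xi\ge0$ on at least one of $O_\pm$. The same holds for $\eta$. There are three cases.

**Case 1: $\xi\ge0$ on $O_-$.** By (8), $u_\vartheta\ge0$ on the southern hemisphere, so $u(\mathsf S)$ is the maximum there. The integral of $\lambda(e^u-1)$ over that hemisphere equals $\int\nu\,d\theta>0$. Hence $u(\mathsf N)>u(\mathsf S)>0$, contrary to Proposition 9.

**Case 2: $\xi\ge0$ on $O_+$ and $\eta\ge0$ on $O_-$.** Consider
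$$w=w_{n_{\pi/4}}=u(\vartheta,\theta)-u(\pi-\vartheta,\tfrac\pi2-\theta).$$
On the arc $\theta=0$, $0\le\vartheta\le\pi/2$, the hypotheses give $w\ge u(\mathsf N)-u(\mathsf S)>0$. On the equator, $w>0$ for $0\le\theta<\pi/4$ by (8). So $n_{\pi/4}$ lies in the closure of the nodal domain containing $\mathsf N$.

By Lemma 6, however, the three nodal curves of $w_{n_s}$ move by an isotopy as $s$ varies, and they never meet $\mathsf N$. The point $n_s$ stays on the middle curve, and another curve separates it from $\mathsf N$. This is a contradiction.

**Case 3: $\eta\ge0$ on $O_+$.** By (8), $u_\vartheta\ge0$ on the northern hemisphere $S_+$. Write $x=(x',x_3)$. The Dirichlet Green function and the Poisson kernel of $S_+$ are
$$G(x,y)=\frac1{2\pi}\operatorname{artanh}\frac{x_3y_3}{1-x'\cdot y'},\qquad P(x,y)=\frac1{2\pi}\,\frac{x_3}{1-x'\cdot y'}.$$
Their averages over $\pm y'$ are at least $x_3y_3/2\pi$ and $x_3/2\pi$, respectively. Therefore the operator
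$$\tilde Gf(x)=\int_{S_+}\Big(G(x,y)-\frac{x_3y_3}{2\pi}\Big)f(y)\,dy$$
preserves order on functions invariant under $H_{e_3}$.

Let $w=u-u\circ R_3$. By (2), $-\Delta w=\lambda(e^u-e^{u\circ R_3})$ is orthogonal to $x_3$ on $S_+$. By convexity, it is at most $\lambda e^uw$. Hence
$$w=\tilde G(-\Delta w)\le\tilde G(\lambda e^uw). \tag{15}$$

The function $\zeta=2\cos\vartheta+\sin\vartheta\,u_\vartheta$ from (3) is positive on $\overline{S_+}$ and equals $\nu$ on the equator. Let $\bar\nu>0$ be the mean of $\nu$. By (3), $-\Delta(\zeta+\mu x_3)=\lambda e^u\zeta$. The harmonic extension of $\nu$ is at least $\bar\nu x_3$. Thus
$$\int_{S_+}G(x,y)\,\lambda e^u\zeta\,dy\le\zeta(x)+(\mu-\bar\nu)x_3 .$$
Next, $e^u\zeta=-\operatorname{div}(e^u\nabla x_3)$. Both $e^u$ and $1-x_3^2$ are nonincreasing in $x_3$ along each meridian of $S_+$. Chebyshev's integral inequality therefore gives
$$\int_{S_+}\lambda e^u\zeta x_3=\int_{S_+}\lambda e^u(1-x_3^2)\ge\frac23\int_{S_+}\lambda e^u=\frac{4\pi}3(\lambda-\bar\nu).$$
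Combining the two estimates,
$$\tilde G(\lambda e^u\zeta)\le\zeta+\tfrac13(\lambda-6-\bar\nu)x_3<\zeta\qquad\text{in }S_+ .$$
Since $w(\mathsf N)>0$ and $w=0$ on the equator, $w/\zeta$ has a positive maximum $c$ at an interior point. By (15), $w\le c\,\tilde G(\lambda e^u\zeta)<c\,\zeta$ at that point, a contradiction.

Hence every solution is axially symmetric. ∎

## 7. The axially symmetric solutions

Let $u\not\equiv0$ depend only on $x=x_3$, so that $E=0$.

**The range of $\lambda$.** If $\lambda\le4$, the bracket in (14) is positive. Multiplying (14) by $g$ and integrating gives $g=0$, contrary to Lemma 8. This recovers the result of [GM1].

Next, (11) gives $\int\rho Q_0\,dt=\mu\int x\rho p_0\,dt$. Multiplying (13) by $\rho$ and integrating then yields
$$(6-\lambda)\int\rho Q_0\,dt=\frac\mu2\int\rho p_0^2\,dt>0.$$
So $\lambda\ne6$, as observed in [SSTW]. Thus $4<\lambda<6$, and $Q_0>0$ by Lemma 8.

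From now on primes denote $x$-derivatives. Formula (13) reads $(e^{-u/2}u')'=e^{-u/2}Q_0/\rho^2$. Hence
$$e^{-u/2}u'\text{ is strictly increasing on }[-1,1]. \tag{16}$$

**Evenness.** Suppose $u$ is not even, and normalize as in (9). By Lemma 6, $w(x)=u(x)-u(-x)$ is negative on some interval $(0,x_0)$ and positive on $(x_0,1]$. Also $u'(0)<0$, so $u(-x)$ is strictly increasing on $[0,1]$ by (16). Convexity and (2) give the contradiction
$$0=\int_0^1\big(e^{u(x)}-e^{u(-x)}\big)x\,dx\ge\int_0^1e^{u(-x)}wx\,dx=\int_0^1\big(e^{u(-x)}-e^{u(-x_0)}\big)wx\,dx>0.$$
So $u$ is even. By (16), $u'>0$ on $(0,1]$, and hence $u(1)>0$.

**Uniqueness.** For $a>0$, let $u_a$ be the solution of $((1-x^2)u')'=\lambda(1-e^u)$ on $(-1,1]$ that is regular at $1$ with $u_a(1)=a$. The nonzero solutions of (1) with axis $e_3$ correspond to the zeros of $\Psi(a)=u_a'(0)$. We show that $\Psi'<0$ at every zero, which implies that there is at most one.

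Fix a zero, write $u=u_a$, and work on $[0,1]$. Put
$$V=\lambda e^u,\qquad F=(1-x^2)u',\qquad\varphi=\partial_au_a,\qquad d=(1-x^2)\varphi'.$$
Then $V$ is increasing and $F'=\lambda-V$. So $F$ is strictly concave, with $F(0)=F(1)=0$. Also $d'=-V\varphi$, $d(1)=0$, $d>0$ just to the left of $1$, and $\Psi'(a)=d(0)$. Differentiation gives
$$(1-x^2)d''-(Fd)'+\lambda d=0.$$

*First, $d$ takes a negative value.* Let $\mathcal M\chi=((1-x^2)\chi)''+F\chi'+\lambda\chi$. If $\chi(0)=0$, integration by parts gives
$$\chi'(0)d(0)+\int_0^1d\,\mathcal M\chi\,dx=0. \tag{17}$$
Put $k=e^{-2u/3}u'^2=(e^{-u/2}u')^2e^{u/3}$, which is strictly increasing by (16). Direct computation gives
$$\mathcal Mx=F-(6-\lambda)x,\qquad\mathcal M(e^{-2u/3}u')=\tfrac29\,k\,(3x-F).$$
By concavity, $3x-F$ has the sign of $x-x_*$ on $(0,1]$, for some $x_*\in[0,1)$. Take $c=k(x_*)\geq 0$ and $\chi=\frac92e^{-2u/3}u'+cx$. Then $\chi(0)=0$, $\chi'(0)\ge0$, and
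$$\mathcal M\chi=(k-c)(3x-F)+c(\lambda-3)x>0\quad\text{almost everywhere}.$$
So (17) rules out $d\ge0$.

*Second, $d(0)<0$.* Otherwise $d$ has consecutive zeros $1>z_1>z_2\ge0$. Then $\varphi$ has exactly one zero $s_1$ in $(z_1,1)$ and exactly one zero $s_2$ in $(z_2,z_1)$. It is negative between them, and $d(s_2)<0<d(s_1)$.

On $[z_2,s_2]$ we have $0\le\varphi\le\varphi(z_2)$, so $|d(x)|\le\varphi(z_2)\int_0^xV\le6x\,\varphi(z_2)$. Integrating $\varphi'$ over this interval gives $1\le-3\log(1-s_2^2)$. Since $(4/3)^3<e$, it follows that $s_2>1/2$.

Green's identity with the function $x$ gives
$$\int_{s_2}^{s_1}(V-2)\varphi x\,dx=s_2d(s_2)-s_1d(s_1)<0,\qquad\int_{s_2}^1(V-2)\varphi x\,dx=s_2d(s_2)<0.$$
The first inequality forces $V(s_1)>2$. Since $\int_{s_2}^1(V-V(s_1))\varphi x\,dx>0$, the second then forces $\int_{s_2}^1\varphi x\,dx<0$.

Green's identity with $\zeta=2x-F$ and (3) now gives $\zeta(s_2)d(s_2)=2\mu\int_{s_2}^1\varphi x\,dx<0$. Hence $F(s_2)<2s_2$, and
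$$\int_{s_2}^1V\,dx=\lambda(1-s_2)+F(s_2)<6-4s_2<4.$$
On the other hand, for small $\epsilon$ the difference $u_{a+\epsilon}-u_a$ has simple zeros near $s_1$ and $s_2$. Apply Lemma 3(a) to the cap bounded by the zero near $s_2$, and let $\epsilon\to0$. This gives $4\pi\int_{s_2}^1V\,dx\ge16\pi$, a contradiction.

Thus $\Psi'(a)<0$, and uniqueness follows. A nonzero solution exists for every $4<\lambda<6$ by Lin [L]; see also [DET] and [SSTW]. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

We recall the reduction of Christodoulou–Yau [CY] and Sun [S]. Stability means that $\int|\nabla f|^2\ge\int Jf^2$ for all $f$ of mean zero on $\Sigma$. By the Gauss equation, the potential is
$$J=|A|^2+\mathrm{Ric}(n,n)=\tfrac12R+\tfrac12|A^\circ|^2+\tfrac34H^2-K\ \ge\ \frac{12\pi}{|\Sigma|}-K .$$
By Hersch's lemma, there is a conformal diffeomorphism $f:\Sigma\to S^2$ with $\int_\Sigma f=0$. Testing with its three components gives
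$$8\pi=\int|\nabla f|^2\ge\int J\ge8\pi.$$
So $J=12\pi/|\Sigma|-K$, and $-\Delta f=Jf+c$ for a constant vector $c$. Since also $-\Delta f=|\nabla f|^2f$ and $f$ is onto, we get $c=0$ and $J=|\nabla f|^2$.

Use $f$ to write the metric of $\Sigma$ as $\frac{|\Sigma|}{4\pi}e^ug_{S^2}$. The identity $J=|\nabla f|^2$ becomes $\Delta u+6(e^u-1)=0$. By Theorem A, $u\equiv0$.

Thus $\Sigma$ has the induced metric and the mean curvature of a geodesic sphere in $\mathbb R^3$ or $\mathbb H^3$. A compact oriented three-manifold with $R\ge-6\varepsilon$ and these boundary data is isometric to the corresponding ball. This is due to Miao [M] and Shi–Tam [ST1] for $\varepsilon=0$, and to Shi–Tam [ST2, Theorem 3.8] for $\varepsilon=1$. ∎
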